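\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\1}{{\bf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bG}{{\bf G}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cX}{{\cal X}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sD}{{\sf D}}
\newcommand{\sH}{{\sf H}}

\begin{document}
\title{THE EXCITED STATES OF HEAVY IONS AND\\ BETHE'S LEVEL DENSITY FORMULA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

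\section{Introduction}

Semiclassical methods give a precise description of the lowest eigenvalue of a heavy atom. Lieb and Simon \cite{LS} showed that its leading term, of order $Z^{7/3}$, is the Thomas-Fermi energy. The Scott correction, of order $Z^2$, was established by Hughes \cite{Hu} and Siedentop and Weikard \cite{SW} for atoms, and by Ivrii and Sigal \cite{IS} for molecules. Solovej and Spitzer \cite{SS} gave a much simpler proof with a new class of coherent states. Their paper is the starting point of this one.

The Dirac-Schwinger term, of order $Z^{5/3}$, was derived by Fefferman and Seco \cite{FS}. Bach \cite{Ba} and Graf and Solovej \cite{GS} showed that Hartree-Fock theory is accurate to $O(Z^{5/3-c})$ for some small $c>0$. Very recently, uniform bounds on the ionization energy and the generalized ionization conjecture were proved in \cite{OAI}.

All of these results concern ground states. A positive ion has infinitely many other bound states, and they fill an interval whose length is of order $Z^{4/3}$. This is smaller than the error term in each of the expansions above. To our knowledge no asymptotic law for these eigenvalues has been proved.

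There is an old prediction. In the shell model, an excited state is obtained by moving particles between the levels of a fixed one-particle operator. Bethe \cite{Be}, working on nuclei, found that if these levels have constant density $g$, then about $\exp(\pi\sqrt{2gE/3})$ states have excitation energy below $E$. See \cite{Le} for later developments and \cite{DF} for the exponential growth of the level density in atoms. Making mathematical sense of the shell model of an atom is one of Simon's problems \cite{Si}.

In this paper we derive Bethe's formula from the many-body Schr\"odinger equation, and with it an asymptotic formula for every eigenvalue below the essential spectrum. In units with $\hbar=2m=e=1$ the Hamiltonian is
\[
H(N,Z)=\sum_{i=1}^N\Bigl(-\Delta_i-\frac{Z}{|x_i|}\Bigr)+\sum_{i<j}\frac1{|x_i-x_j|}
\qquad\text{on }\ \bigwedge^NL^2(\R^3;\mathbb C^2).
\]
For $N<Z$ it has infinitely many eigenvalues $E_1\le E_2\le\dots$ below its essential spectrum, counted with multiplicity. They converge to the ground state energy of $H(N-1,Z)$; see \cite{RS}. Put $\lambda=N/Z$, and let $\sigma$, $V$ and $\mu>0$ be the solution of the Thomas-Fermi equations
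\begin{equation}\label{TF}
\sigma=\frac{V_+^{3/2}}{3\pi^2},\qquad V=\frac1{|x|}-\sigma*\frac1{|x|}-\mu,\qquad\int\sigma=\lambda ,
\end{equation}
where $t_+=\max\{t,0\}$. The Thomas-Fermi density of states at the Fermi level is
\[
g=\frac1{2\pi^2}\int V_+^{1/2}\,dx .
\]
Both $\mu$ and $g$ depend only on $\lambda$.

\begin{thm}[Bethe's formula]\label{main}
Let $\Lambda\subset(0,1)$ be a compact interval. There is a set of exceptional pairs $(N,Z)$ of integers, of which $O(X^{2-1/200})$ have $Z\le X$, with the following property. As $Z\to\infty$ through non-exceptional pairs with $N/Z\in\Lambda$,
\begin{equation}\label{eq:main}
E_k-E_1=Z^{4/3}\min\Bigl\{\frac{3(\ln k)^2}{2\pi^2gZ},\ \mu\Bigr\}+o(Z^{4/3}),
\end{equation}
uniformly in $k\ge1$. In particular, if $E$ stays in a compact subset of $(0,\mu)$, then
\[
\#\{k:\ E_k\le E_1+EZ^{4/3}\}=\exp\Bigl[\bigl(\pi\sqrt{2gE/3}+o(1)\bigr)\sqrt Z\Bigr].
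\]
\end{thm}

This follows from Lemmas \ref{lower} and \ref{upper}. They also show that $E_1$ equals the reduced Hartree-Fock energy plus an exchange term, up to $o(Z^{4/3})$.

The theorem covers almost all positive ions, but not all of them, and it says nothing about neutral atoms or molecules. The exceptional set has an arithmetic origin. With $L=Z^{1/3}$, the one-electron levels that matter correspond to the lattice points within distance $L^{-1/2}$ of a curve of length of order $L$. Counting these for every $L$ is a problem of the same kind as the Gauss circle problem at its conjectured exponent. We count them on average over $N$ and $Z$, in the spirit of Kendall \cite{Ke}.

There are two further difficulties. First, the shell structure changes the mean field. This moves the levels by as much as the width of the window in which they have to be counted. We therefore prove equidistribution simultaneously for a class of potentials that contains the self-consistent one. Second, the correlation energy has to be shown to be $o(Z^{4/3})$ in every bound state.

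Several ingredients have predecessors. The lattice sum that describes the shell structure appears in \cite{ES,CFS}. A non-degeneracy property of the orbits in a neutral Thomas-Fermi atom was proved with computer assistance in \cite{FS2}. We need a different property, for ions, and obtain it from the maximum principle. Our correlation estimate starts from a decomposition of the Coulomb potential into balls, as in \cite{FL,Ba,GS}. It controls particle-hole pairs by their excitation energy, as is done for the homogeneous Fermi gas in \cite{HPR,BNPSS}.

Section \ref{s:pre} contains the tools and the facts about Thomas-Fermi theory. The lattice point estimate is in Section \ref{s:phase}. In Section \ref{s:dens} we use it to estimate the density of the Fermi sea, and in Section \ref{s:sc} we count the self-consistent levels. Section \ref{s:corr} treats the correlation energy, and Section \ref{s:proof} completes the proof. Two lemmas on one-particle operators are proved in the appendices.

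\section{Preliminaries}\label{s:pre}

\subsection{Analytic tools}

Throughout the paper,
\[
h=L^{-1}=Z^{-1/3},\qquad \delta=1/100,\qquad r=|x|,
\]
and $h$ is small. We write $a\lesssim b$ for $a\le Cb$, and $a\preceq b$ for $a\le C(\ln L)^Cb$. All constants are uniform for $\lambda\in\Lambda$. We use without comment Hardy's inequality, the Cwikel-Lieb-Rozenblum (CLR) bound, Agmon's estimate and the min-max principle.

The density of a one-particle operator $\gamma$, summed over spin, is $\rho_\gamma$. We put $D(\rho)=\frac12\iint\rho(x)\rho(x')|x-x'|^{-1}dx\,dx'$. If $\rho$ is radial and has charge $\cQ(R)$ in the ball of radius $R$, then
\begin{equation}\label{dual}
D(\rho)=\frac12\int_0^\infty\frac{\cQ(R)^2}{R^2}\,dR=2\pi\sup_\psi\Bigl(\int\psi\rho\Bigr)^2 .
\end{equation}
The supremum is over radial $\psi$ with $\psi(\infty)=0$ and $\|\nabla\psi\|_2=1$. Such functions satisfy $|\psi|\lesssim r^{-1/2}$.

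After a dilation, $Z^{-4/3}H(N,Z)$ becomes
\[
\sH=\sum_i\Bigl(-h^2\Delta_i-\frac1{|x_i|}\Bigr)+h^3\sum_{i<j}\frac1{|x_i-x_j|}.
\]
We put $H_0=-h^2\Delta-V$. The reduced Hartree-Fock functional is
\begin{equation}\label{rHF}
\begin{split}
\cR(\gamma)&=\Tr(-h^2\Delta-r^{-1})\gamma+h^3D(\rho_\gamma)\\
&=\Tr H_0\gamma+h^{-3}D(h^3\rho_\gamma-\sigma)-\mu\Tr\gamma-h^{-3}D(\sigma).
\end{split}
\end{equation}

\begin{thm}[Reduced Hartree-Fock minimizer \cite{So}]\label{exist}
For $N<Z$, the functional $\cR$ has a minimizer $\gamma_*$ among the operators $0\le\gamma\le1$ of trace $N$. It can be chosen invariant under rotations of space and spin. For some constant $c_*$, the operator
\[
H_*=H_0+(h^3\rho_{\gamma_*}-\sigma)*r^{-1}-c_*
\]
satisfies $\1(H_*<0)\le\gamma_*\le\1(H_*\le0)$.
\end{thm}

We call a radial function $\varphi$ \emph{admissible} if
\[
\|\nabla\varphi\|_2+|\varphi(\infty)|\le Ah^{3/2-\delta}.
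\]
Here $A$ is any fixed number, and constants may depend on it. We also need the weight
\[
U(x)=1+(|x|+h^2)^{-1}.
\]
The next lemma is proved in Appendix \ref{a:proj}.

\begin{lemma}[Bounds on spectral projections]\label{proj}
Let $\varphi$ be admissible, $H=H_0+\varphi$, $e\ge h$ and $\Pi_e=\1(|H|\le e)$. Then
\begin{gather}
\|\varphi f\|\lesssim h^{1/2-\delta}\bigl(h\|f\|+\|H_0f\|\bigr),\label{rel}\\
\Pi_e\,r^{-1/2}\,\Pi_e\lesssim(e/h)^{3/8},\qquad 1+r^{-1}\lesssim1+|H|/h,\label{op}\\
\rho_{\1(H\le0)}\lesssim h^{-3}U^{3/2},\qquad \rho_{\Pi_e}(x)\lesssim h^{-3}e\,U(x)^{2/3}\quad\text{if }e\lesssim U(x),\label{pt}\\
\Tr\bigl[(1+r^{-1}-h^2\Delta)\1(-e\le H\le0)\bigr]\lesssim h^{-3}\min\{e,1\}.\label{tr}
\end{gather}
\end{lemma}

\subsection{Thomas-Fermi theory}

By \cite{LS,Li}, the potential $V$ is radial, and $Y=rV$ solves
\[
Y''=\tfrac4{3\pi}\,r^{-1/2}Y_+^{3/2},\qquad Y(0)=1 .
\]
It has a single zero $R_0$, and $Y=\mu(R_0-r)$ for $r\ge R_0$. Near $0$, the function $Y$ is smooth in $\sqrt r$ and $\lambda$, with $Y=1+br+O(r^{3/2})$. To the left of $R_0$ it is smooth in $\sqrt{R_0-r}$ and $\lambda$, with $Y=\mu(R_0-r)+O((R_0-r)^{7/2})$. To see that $\lambda$ is a smooth parameter, rescale so that $Y(1)=0$ and $Y'(1)=-m$. Then $Y/m$ solves the same equation with an extra factor $\sqrt m$. Hence $Y(0)/m=(1-\lambda)^{-1}$ has a positive derivative in $m$.

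The linearized operator on $(0,R_0)$ is
\[
\cL=\p_r^2-\frac{3Y''}{2Y}.
\]
Its kernel is spanned by $W_1=3Y+rY'$ and $W_2=\p_\lambda Y$, and $W_2(0)=0$. The operator $\cL$ obeys the maximum principle. Thus a non-zero element of the kernel has at most one zero in $[0,R_0]$. Moreover, if $\cL F>0$ and $F$ vanishes at two points, then $F<0$ between them and $F>0$ outside.

Let $G=rY=r^2V$ and $M=\max G$. Differentiating the equation for $Y$ gives, for any constant $y$,
\begin{equation}\label{ident}
\cL G'=Y'',\qquad \cL\bigl(2(G-y)-rG'\bigr)=-rY''\Bigl(4-\frac{3y}G\Bigr).
\end{equation}
If $G'=0$ and $G''\ge0$ at some point, the first identity forces $G'>0$ from there on, which is impossible. So $G$ has a single critical point $r_c$, and it is a non-degenerate maximum. We write $G=M-\xi^2$ with $\xi$ increasing in $r$.

A classical orbit of energy zero and squared angular momentum $y\in[0,M]$ fills the interval $[r_-(y),r_+(y)]$ on which $G\ge y$. We define
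\begin{equation}\label{I}
I[W](y)=\int_{r_-}^{r_+}\frac{W\,dr}{\sqrt{G-y}}=\int_0^\pi\Bigl(W\frac{dr}{d\xi}\Bigr)\bigl(\sqrt{M-y}\,\cos u\bigr)\,du .
\end{equation}
The time of flight, the fraction of time spent inside radius $R$, and the time average of a radial function $\psi$ are
\[
T(y)=\tfrac12I[r],\qquad\tau_y(R)=\frac{I[r\1_{r<R}]}{I[r]},\qquad\bar\psi(y)=\frac{I[r\psi]}{I[r]} .
\]
The function $T$ is Lipschitz and bounded away from zero, and
\begin{equation}\label{g}
g=\frac2\pi\int_0^MT(y)\,dy .
\end{equation}
By \eqref{I}, the total variation of $I[r\psi]$ is at most $C\int_0^{R_0}(|\psi|+r|\psi'|)\,dr$. Hence
\begin{equation}\label{BV}
\sup|\bar\psi|+\operatorname{Var}\bar\psi\lesssim\|\nabla\psi\|_2+|\psi(\infty)| .
\end{equation}

\begin{lemma}[Non-degeneracy of the orbits]\label{nondeg}
Let $\bG=(I[W_1],I[W_2])$. Its first derivatives in $(y,\lambda)$ are bounded, its second derivatives are $O(\ln(2+1/y))$, and it is smooth at $y=M$. Moreover, $|\bG|\gtrsim1$ and
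\[
|\det(\bG(y),\bG(y'))|\gtrsim|y-y'|,\qquad y,y'\in[0,M].
\]
\end{lemma}

\begin{proof}
The functions $W_i\,dr/d\xi$ are $C^1$ in $(\xi,\lambda)$, are smooth near $\xi=0$, and have second derivatives $O(r^{-1/2})$. So the regularity follows from \eqref{I}. Since $W_2$ has one sign, $|I[W_2]|\gtrsim1$. It remains to show that $I[W_1]/I[W_2]$ has no critical point. Suppose therefore that $\cL W=0$, $W\ne0$ and $I[W](y_0)=0$. We prove that $\p_yI[W](y_0)\ne0$.

If $y_0=M$, then $W(r_c)=0$, so $W''(r_c)=0$ and $W'(r_c)\ne0$. By \eqref{I}, $\p_yI[W]$ is then a non-zero multiple of $d^2r/d\xi^2$ at $\xi=0$, hence of $G'''(r_c)$. By \eqref{ident}, $G'''(r_c)=Y''(r_c)>0$.

Now let $y_0<M$. With $G$ as the variable of integration,
\[
I[W](y_0)=\int_{y_0}^M\Bigl[\frac W{G'}(r_-(y))-\frac W{G'}(r_+(y))\Bigr]\frac{dy}{\sqrt{y-y_0}} .
\]
Thus for some $y_1\in(y_0,M)$ the ratio $W/G'$ has the same value $-c_0$ at both points $r_\pm(y_1)$. We have $c_0\ne0$, and we may assume that $c_0>0$. Then $W<0$ on $[0,r_-(y_1)]$. The function $F=W+c_0G'$ vanishes at $r_\pm(y_1)$, and $\cL F>0$. So $F>0$ at the two points $r_\pm=r_\pm(y_0)$.

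Put $F_0=2(G-y_0)-rG'$. Choose $c_1$ and $c_2$ so that $\tilde F=F-c_1G'-c_2F_0$ vanishes at $r_\pm$. This means that $c_1-c_2r_\pm=(F/G')(r_\pm)$, and therefore $c_2>0$. By \eqref{ident}, on $(r_-,r_+)$ we have
\[
\frac{\cL\tilde F}{Y''}\ge c_0-c_1+c_2r_-=-\frac W{G'}(r_-)>0 .
\]
Hence $\tilde F<0$ there. Now $I[G']\equiv0$, and an integration by parts gives
\[
I[F_0](y)=4\int(G-y)_+^{1/2}dr+2(y-y_0)I[1](y).
\]
The derivative of the right side vanishes at $y_0$. Therefore
\[
\p_yI[W](y_0)=\p_yI[\tilde F](y_0)=\frac12\int_{r_-}^{r_+}\frac{\tilde F\,dr}{(G-y_0)^{3/2}}<0 .\qedhere
\]
\end{proof}

\section{Equidistribution of the classical phases}\label{s:phase}

To the angular momentum $l\ge0$ we assign
\[
y_l=h^2(l+\tfrac12)^2,\qquad\theta_l=\frac1{\pi h}\int_0^\infty(G-y_l)_+^{1/2}\,\frac{dr}r .
\]
For an interval $\cI$ of bounded length in $[0,C]$ we have $\sum_{y_l\in\cI}(2l+1)=L^2|\cI|+O(L)$.

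We call $(N,Z)$ \emph{generic} if
\begin{equation}\label{disc}
\Bigl|\sum_{y_l\in\cI}(2l+1)\bigl(\1_{J+\Z}(\theta_l-\tfrac12)-|J|\bigr)\Bigr|\le L^{3/2+\delta}w^{1/2}
\end{equation}
for all $w\in[L^{-1},\frac12]$ and all intervals $\cI\subset[0,M]$ and $J\subset[-w,w]$.

\begin{thm}[Most pairs are generic]\label{generic}
The number of non-generic pairs with $N/Z\in\Lambda$ and $Z\le X$ is $O(X^{2-1/200})$.
\end{thm}

\begin{proof}
We treat $(\ln L,\lambda)$ as real variables in a small square of fixed size. We extend $\theta_l$ smoothly, as a function of $y_l$, slightly beyond $M$. Lemma \ref{nondeg} remains true in this larger range. If the square is small enough, the range contains, throughout the square, every $l$ that has $y_l\le M$ somewhere in it.

In the original units the function $Y$ is replaced by $L^3Y(Lr)$. Hence the gradient of $\theta_l$ in our two variables is
\[
\nabla\theta_l=\frac L{2\pi}\bG(y_l).
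\]
Let $\chi\ge0$ be a smooth cutoff in the square, and let $F$ be a bounded $1$-periodic function of mean zero. Norms of $F$ are taken over one period. Since $|\bG|\gtrsim1$, the integrals of $|F(\theta_l)|$ and $F(\theta_l)^2$ over the support of $\chi$ are at most $C\|F\|_1$ and $C\|F\|_2^2$, respectively.

For $l\ne l'$, let ${\bf v}$ be the vector field with ${\bf v}\cdot\nabla\theta_l=0$ and ${\bf v}\cdot\nabla\theta_{l'}=1$. By Lemma \ref{nondeg}, the determinant of $\bG(y_l)$ and $\bG(y_{l'})$ is at least $c|y_l-y_{l'}|$ in modulus, and its gradient is $\preceq|y_l-y_{l'}|$. Thus
\[
|\operatorname{div}(\chi{\bf v})|\preceq\frac1{L|y_l-y_{l'}|}=\frac L{|l-l'|(l+l'+1)} .
\]
Let $F_1$ be a periodic primitive of $F$ with $|F_1|\le\|F\|_1$. Then
\[
\Bigl|\int\chi F(\theta_l)F(\theta_{l'})\Bigr|=\Bigl|\int F(\theta_l)F_1(\theta_{l'})\operatorname{div}(\chi{\bf v})\Bigr|\preceq\frac{L\|F\|_1^2}{|l-l'|(l+l'+1)} .
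\]
Summing, we find for any set $S$ of indices that
\begin{equation}\label{var}
\int\chi\Bigl|\sum_{l\in S}(2l+1)F(\theta_l)\Bigr|^2\preceq L\|F\|_2^2\sum_{l\in S}(2l+1).
\end{equation}

Fix a dyadic $w$. Apply \eqref{var} with $S$ a dyadic interval of integers and $F(\theta)=\1_{J+\Z}(\theta-\frac12)-|J|$, where $J$ is a dyadic subinterval of $[-w,w]$ of length at least $wL^{-2}$. The sum of the right sides over all these $S$ and $J$ is $\preceq L^3w$. Any product of two intervals lies between two unions of $O(\ln^2L)$ dyadic products, which differ by $O(L^{-2})$ in the $J$-direction. Hence the supremum over $\cI$ and $J$ of the left side of \eqref{disc} has mean square $\preceq L^3w$.

By Chebyshev's inequality, \eqref{disc} holds with any fixed small constant on the right, for all $w$, outside a set of measure $\preceq L^{-2\delta}$. When $N$ and $Z$ change by at most $1$, each $\theta_l$ changes by $O(L^{-2})$. So the unit cell around a non-generic integer pair lies in such a set. The proportion of non-generic pairs is thus $\preceq Z^{-1/150}$.
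\end{proof}

From now on $(N,Z)$ is generic.

\section{Semi-classical estimate of the density}\label{s:dens}

Let $H_l$ be the radial part of $H_0$ in the channel $l$, without spin. Let $N_l(E)$ be the number of its eigenvalues below $E$, and put
\[
N_l=N_l(0),\qquad q_l(R)=\Tr\bigl[\1(H_l<0)\1_{r<R}\bigr].
\]
We may assume that $H_0$ has no eigenvalue within $h^{10}$ of zero. This can be arranged by adding to $V$ a constant of size $O(h^5)$, which affects none of our estimates.

In a given channel we write $y=y_l$, $\nu=\sqrt y$ and $\Phi=G-y$. We call the channel \emph{regular} if $\min\{\nu,M-y\}\ge h^{1/2+\delta}$, and a \emph{bulk} channel if $\min\{y,M-y\}\ge h^{1/20}$. Channels with $y\ge M$ have $N_l=0$, and those with $y\ge M+Ch$ have no spectrum below $h$. The irregular channels with $y\le M+Ch$ satisfy
\begin{equation}\label{irr}
\sum(2l+1)\lesssim L^{3/2-\delta}.
\end{equation}
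The following lemma is proved in Appendix \ref{a:rad}.

\begin{lemma}[The radial problem]\label{rad}
{\rm(a)} For $|E|\lesssim h$ we have $|N_l(E)-\theta_l|\lesssim\ln L$.

{\rm(b)} In a regular channel, for $|E|\lesssim h$,
\[
N_l(E)=\Bigl\lfloor\theta_l+\frac12+\frac{E\,T(y)}{\pi h}+O\Bigl(\frac h\nu+\frac h{M-y}\Bigr)\Bigr\rfloor .
\]

{\rm(c)} Let $y<M$, $R>0$ and $\e=h/\nu+hR|\Phi(R)|^{-3/2}$. Then
\[
\Bigl|q_l(R)-\frac1{\pi h}\int_0^R\Phi_+^{1/2}\frac{dr}r-\tau_y(R)(N_l-\theta_l)\Bigr|\preceq\min\{1,\e\}.
\]
If $\Phi(R)<0$, then $\e$ may be replaced by $\e^3$.

{\rm(d)} In a bulk channel, a normalized eigenfunction $u$ with eigenvalue $|E|\le h^{5/4}$ satisfies, for all radial $\psi$,
\[
|\langle u,\psi u\rangle-\bar\psi(y)|\lesssim h^{1/6}\|\nabla\psi\|_2 .
\]
\end{lemma}

\begin{thm}[Density of the Fermi sea]\label{dens}
Let $P_0=\1(H_0<0)$. Then
\[
D(h^3\rho_{P_0}-\sigma)\lesssim h^{3-2\delta},\qquad|\Tr P_0-N|\lesssim h^{-3/2-\delta}.
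\]
\end{thm}

\begin{proof}
Let $\cQ(R)$ be the charge of $h^3\rho_{P_0}-\sigma$ inside radius $R$. We sum Lemma \ref{rad}(c) with the weights $2h^3(2l+1)$. The midpoint rule gives
\[
h^2\sum_l(2l+1)(G-y_l)_+^{1/2}=\tfrac23G_+^{3/2}+O(h^{3/2}G_+^{3/4}),
\]
and $\frac4{3\pi}\int_0^RG_+^{3/2}dr/r$ is the charge of $\sigma$ inside radius $R$. With $R_1=\min\{R,1\}$, the errors in Lemma \ref{rad}(c) add up to
\[
\preceq h(hR_1)^{2/3}+h^2R_1^{1/2}+h^3 .
\]
Hence for $R\ge h^{3/2}$,
\begin{equation}\label{saw}
\Bigl|\cQ(R)-2h^3\sum_{y_l<M}(2l+1)(N_l-\theta_l)\tau_{y_l}(R)\Bigr|\preceq h^{3/2}R_1^{2/3}.
\end{equation}
For $R\le h^{3/2}$ we have $|\cQ(R)|\lesssim R^{3/2}$ by \eqref{pt}. This range and the error in \eqref{saw} contribute $\preceq h^3$ to the integral in \eqref{dual}.

It remains to estimate the sum in \eqref{saw}. We claim that for all intervals $\cI\subset[0,M]$,
\begin{equation}\label{partial}
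\Bigl|\sum_{y_l\in\cI}(2l+1)(N_l-\theta_l)\Bigr|\lesssim L^{3/2+\delta}.
\end{equation}
With $\lfloor\theta_l+\frac12\rfloor$ in place of $N_l$, this follows by integrating \eqref{disc} over an endpoint of $J$. In a regular channel the two integers agree unless $\theta_l-\frac12$ is within $Ch^{1/2-\delta}$ of an integer. By \eqref{disc}, such channels have total weight $O(L^{3/2+\delta})$. The irregular channels are controlled by \eqref{irr} and Lemma \ref{rad}(a). This proves \eqref{partial}.

The sum in \eqref{saw} is the charge inside radius $R$ of the radial measure
\[
\psi\mapsto2h^3\sum_{y_l<M}(2l+1)(N_l-\theta_l)\bar\psi(y_l).
\]
By summation by parts, \eqref{BV} and \eqref{partial}, this is at most $Ch^{3/2-\delta}\|\nabla\psi\|_2$ if $\psi(\infty)=0$. The first claim now follows from \eqref{dual}, and the second by letting $R\to\infty$ in \eqref{saw}.
\end{proof}

\section{Semiclassics for the self-consistent potential}\label{s:sc}

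We label the radial eigenvalues of $H_0+\varphi$ by an index $j$ and call them levels. The level $j$ has energy $e_j$, angular momentum $l(j)$ and multiplicity $d_j=2(2l(j)+1)$.

\begin{thm}[Equidistribution of the levels]\label{levels}
Let $\varphi$ be admissible. For all intervals $\cI\subset[0,\infty)$ and $J\subset[-Ah^{3/2-\delta},Ah^{3/2-\delta}]$,
\[
\sum_{j:\ y_{l(j)}\in\cI,\ e_j\in J}d_j=h^{-3}|J|\,\frac2\pi\int_{\cI\cap[0,M]}T(y)\,dy+O(h^{-3/2+\delta/2}).
\]
The error is uniform in $\varphi$, $\cI$ and $J$.
\end{thm}

\begin{proof}
By \eqref{rel} and the operator monotonicity of the square root, $|\varphi|\lesssim h^{1/2-\delta}(h+|H_0|)$. By the min-max principle, the $n$-th eigenvalues $E$ of $H_l$ and $e$ of $H_l+\varphi$ near zero satisfy
\begin{equation}\label{shift}
|e-E|\lesssim h^{1/2-\delta}(h+|E|).
\end{equation}
In particular, $e\in J$ implies $|E|\lesssim h^{3/2-\delta}$.

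The irregular channels contribute $\preceq L^{3/2-\delta}$, by \eqref{irr} and Lemma \ref{rad}(a). By Lemma \ref{rad}(b), a regular channel contributes at most one level, and only if $\theta_l-\frac12$ is within $Ch^{1/2-\delta}$ of an integer. By \eqref{disc}, the regular channels outside the bulk thus contribute $O(L^{3/2-1/20+\delta})$. Their share of the main term obeys the same bound.

In a bulk channel, $E$ is at distance at least $ch$ from the rest of the spectrum of $H_l$. First order perturbation theory, with \eqref{rel} and Lemma \ref{rad}(d), gives
\[
e=E+\langle u,\varphi u\rangle+O(h^{2-2\delta})=E+\bar\varphi(y)+O(h^{5/3-\delta}).
\]
So the channel has a level in $J$ if and only if
\begin{equation}\label{arc}
\theta_l-\tfrac12\in\Z+\frac{T(y)}{\pi h}\bigl(\bar\varphi(y)-J\bigr),
\end{equation}
up to an error $O(h^{2/3-\delta})$ in the endpoints.

By \eqref{BV}, we can divide the bulk part of $\cI$ into $O(L^{1/8})$ intervals on each of which $y$ and $h^{-3/2+\delta}\bar\varphi(y)$ vary by at most $h^{1/8}$. On each of them, the endpoints in \eqref{arc} are constant up to $O(h^{5/8-\delta})$. We apply \eqref{disc} to each interval, with $w=Ch^{1/2-\delta}$. This gives the main term, with a total error
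\[
O\bigl(L^{1/8}L^{5/4+3\delta/2}+L^2h^{5/8-\delta}\bigr)=O(L^{11/8+3\delta/2}).\qedhere
\]
\end{proof}

The same perturbation argument shows that in a bulk channel the eigenfunction of $H_l+\varphi$ differs from $u$ by $O(h^{1/2-\delta})$ in the norm $\|f\|+\|H_0f\|/h$. By \eqref{op}, Lemma \ref{rad}(d) therefore also holds for the eigenfunctions of $H_0+\varphi$ with $|e_j|\lesssim h^{3/2-\delta}$.

\begin{thm}[The self-consistent potential is admissible]\label{adm}
The function $H_*-H_0$ is admissible, with $A$ depending only on $\Lambda$.
\end{thm}

\begin{proof}
By Theorem \ref{dens}, $\Tr P_0$ differs from $N$ by $O(h^{-3/2-\delta})$. By Theorem \ref{levels} with $\varphi=0$, we can correct this by partially filling or emptying levels of $H_0$ of size $O(h^{3/2-\delta})$. We obtain an invariant $\gamma$ of trace $N$ with
\[
\Tr H_0(\gamma-P_0)\lesssim h^{-2\delta},\qquad D\bigl(h^3(\rho_\gamma-\rho_{P_0})\bigr)\lesssim h^{3-2\delta}.
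\]
For the second bound we used that the normalized density of each of these levels has $D\lesssim1$, by \eqref{dual} and \eqref{op}.

Now $\cR(\gamma_*)\le\cR(\gamma)$ and $\Tr H_0\gamma_*\ge\Tr H_0P_0$. Hence \eqref{rHF} and Theorem \ref{dens} give $D(h^3\rho_{\gamma_*}-\sigma)\lesssim h^{3-2\delta}$. This says that $\varphi=(h^3\rho_{\gamma_*}-\sigma)*r^{-1}$ is admissible.

By \eqref{shift} and Theorem \ref{levels}, the number of negative eigenvalues of $H_0+\varphi$ is $N+O(h^{-3/2-\delta})$. At most $N$ of its eigenvalues lie below $c_*$, and at least $N$ do not exceed $c_*$. Theorem \ref{levels} thus gives $|c_*|\lesssim h^{3/2-\delta}$.
\end{proof}

\section{An estimate on the correlation energy}\label{s:corr}

We put
\[
P=\1(H_*<0),\qquad Q=1-P,\qquad\gamma_0=\gamma_*-P .
\]
Then $\gamma_0\ge0$ is supported on the kernel of $H_*$, and $\Tr\gamma_0=o(h^{-3/2})$ by Theorem \ref{levels}. The exchange energy and the reference energy are
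\[
\cX(\gamma)=\frac12\iint\frac{|\gamma(x,x')|^2}{|x-x'|}\,dx\,dx',\qquad\cE=\cR(\gamma_*)-h^3\cX(P).
\]

Fix a smooth radial function $0\le\chi\le1$, $\chi\not\equiv0$, supported in the unit ball. For $s>0$ and $z\in\R^3$ let $X=\chi((\cdot-z)/s)$. By scaling,
\[
\frac1{|x-x'|}=\int X(x)X(x')\,dm,\qquad dm=c_\chi s^{-5}\,ds\,dz .
\]
Put $n_X=\Tr X\gamma_*$. By \eqref{pt},
\begin{equation}\label{nX}
\Tr XP\le n_X\lesssim s^3h^{-3}U(x)^{3/2}\qquad\text{whenever }|x-z|\le s .
\end{equation}
Since $XPX\le\min\{1,n_X\}X$, the exchange operator satisfies
\begin{equation}\label{exch}
\cK:=\int XPX\,dm\lesssim h^{-1}U^{1/2}.
\end{equation}

\begin{thm}[Correlation estimate]\label{corr}
Let $\Psi$ be a normalized $N$-electron state in the form domain of $\sH$, with one-particle density matrix $\gamma$. Let $K=\Tr H_*(\gamma-P)\ge0$. Then
\[
\langle\Psi,\sH\Psi\rangle\ge\cE+K-Ch^\delta(1+K).
\]
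\end{thm}

\begin{proof}
Put $\gamma_p=Q\gamma Q$, $\gamma_h=P(1-\gamma)P$ and $\Gamma=Q\gamma P$. Then $K=\Tr|H_*|(\gamma_p+\gamma_h)$. By Theorem \ref{levels}, $H_*$ has $O(h^{-3/2})$ eigenvalues in $[-h^{3/2},h^{3/2}]$. Therefore
\begin{equation}\label{W}
\cW:=\Tr(1+|H_*|/h)(\gamma_p+\gamma_h+\gamma_0)\lesssim h^{-3/2}(1+K).
\end{equation}
By \eqref{op}, $\Tr U(\gamma_p+\gamma_h+\gamma_0)\lesssim\cW$. We shall also use that $\gamma\le2P+2\gamma_p$ and $U^{3/2}\lesssim h^{-1}U$. We denote by $\pi_j$, $j\ge0$, the spectral projection on $2^j\le1+|H_*|/h<2^{j+1}$.

Let $\dG$ denote second quantization, and $\langle\,\cdot\,\rangle$ the expectation in $\Psi$. The repulsion equals $\frac12\int(\dG(X)^2-\dG(X^2))\,dm$. Completing the square gives
\begin{gather*}
\langle\sH\rangle=\cE+K+\frac{h^3}2\int I_X\,dm,\\
I_X=\bigl\langle(\dG(X)-n_X)^2\bigr\rangle-\Tr X^2\gamma+\Tr XPXP .
\end{gather*}
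We bound $I_X$ from below in four ranges, using the lengths
\[
s_0=h^{3/2+\delta},\qquad s_1=h^{4/3},\qquad s_2=h^{1/2-\delta}.
\]
By the \emph{cost} of a negative term we mean $h^3$ times its integral against $dm$. We must show that each cost is $O(h^\delta(1+K))$.

\emph{Small balls, $s<s_0$.} Since $\dG(X)^2\ge\dG(X^2)$, we have $I_X\ge-2n_X\Tr X\gamma$. By \eqref{nX} and \eqref{pt}, the cost is
\[
\lesssim s_0^2\int U^{3/2}\rho_\gamma\preceq s_0^2(h^{-3}+h^{-1}\cW)\lesssim h^{2\delta}(1+K).
\]

\emph{Balls near the nucleus, $s_0\le s\le s_2$ and $|z|\le2s$.} Here we use $I_X\ge-\Tr X^2\gamma$. The integral of $X^2$ over this range is at most $CU\1_{r\le3s_2}$. So the cost is $\lesssim s_2^{1/2}+h^3\cW$.

\emph{Large balls, $s>s_2$.} With $v_X=\Tr PXQXP$ we have $I_X\ge-\Tr X^2(\gamma-P)-v_X$. The integral of $X^2$ is a constant of size $1/s_2$, and $\Tr(\gamma-P)=\Tr\gamma_0$. So the first term costs $O(h^{3/2}/s_2)$. For the second term we claim that
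\begin{equation}\label{v}
\int v_X\,dz\lesssim h^{-2}(s^2+s^3)\qquad\text{for all }s>0 .
\end{equation}
This gives the cost $O(hs_2^{-2})=O(h^{2\delta})$.

For $s\le h$, \eqref{v} follows from $v_X\le\Tr XP$. For $s\ge h$ we write $v_X=\sum\|QXu\|^2$, where $u$ runs over the eigenfunctions in the range of $P$, with eigenvalues $-e$. Put $e_s=h(1+1/s)$. By \eqref{tr}, the terms with $e\le e_s$ contribute $O(s^3h^{-3}e_s)$. For the others we use $\|QXu\|\le e^{-1}\|[H_*,X]u\|$ and
\[
\int\|[H_*,X]u\|^2dz\lesssim h^2s\,(1+h^2\|\nabla u\|^2).
\]
Summing dyadically in $e$ by means of \eqref{tr}, we get $O(h^{-1}s/e_s)$. This proves \eqref{v}.

\emph{The main range, $s_0\le s\le s_2$ and $|z|>2s$.} On each of these balls, $U$ is comparable to $U(z)\lesssim1/s$. Put
\begin{gather*}
\sB=\dG(PXQ),\qquad\sD_p=\dG(QXQ),\qquad\sD_h=\Tr XP-\dG(PXP),\\
\sD=\sD_p-\sD_h-\Tr X\gamma_0 .
\end{gather*}
Then $\dG(X)-n_X=\sD+\sB+\sB^*$. Its square is
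\[
(\sD+2\sB)^*(\sD+2\sB)-2\sB^*\sB+\sB^2+\sB^{*2}+[\sB,\sB^*]+[\sB,\sD]+[\sD,\sB^*].
\]
The commutators are one-body operators. Comparing the four blocks with respect to $P$ and $Q$, we find that their sum is
\[
\dG\bigl(X^2-(QXQ)^2-2XPX+(PXP)^2\bigr).
\]
Also $\|\sB^*\Psi\|^2\le\|\sB\Psi\|^2+v_X$. Consequently,
\begin{equation}\label{IX}
\begin{split}
I_X\ge{}&\|(\sD+2\sB)\Psi\|^2-\Tr(QXQ)^2\gamma\\
&-4\|\sB\Psi\|^2-2v_X^{1/2}\|\sB\Psi\|-2\Tr XPX(\gamma_p+\Gamma+\Gamma^*).
\end{split}
\end{equation}

If $s>s_1$, the first line of \eqref{IX} is at least $-\Tr X\gamma_p$. If $s\le s_1$, we put $\eta=s/s_1$ and use
\[
\|f+f'\|^2\ge(1-\eta)\|f\|^2-\eta^{-1}\|f'\|^2,\quad\sD_p^2\ge\dG((QXQ)^2),\quad0\le\sD_h\le n_X .
\]
The first line is then at least
\[
-\eta\Tr X\gamma_p-C\eta^{-1}\bigl(n_X\Tr X(\gamma_h+\gamma_0)+\|\sB\Psi\|^2\bigr).
\]
Apart from the term with $\sB$, the total cost of the first line is
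\[
\preceq h^3\bigl(s_1^{-1}+s_1^2h^{-4}\bigr)\cW\lesssim h^{1/6}(1+K).
\]

We turn to the terms with $\sB$. In what follows $x$ includes the spin variable. Let $a_j(x)$ be the annihilation operator of the kernel $(Q\pi_j)(\cdot,x)$, and $c_j(x)$ the creation operator of $(P\pi_j)(\cdot,x)$. Then $\sB=\int X(x)c(x)a(x)\,dx$, where $a=\sum a_j$ and $c=\sum c_j$. Choose $n=n(x)$ with $2^nh$ comparable to $U(x)$, and write
\[
ca=c\sum_{j>n}a_j+\sum_{j\le n}c_{\le j}\,a_j-\sum_ja_{\le\min\{j-1,n\}}\,c_j .
\]
The last two sums have $O(\ln L)$ terms. By \eqref{pt},
\[
\|c\|^2\lesssim h^{-2}2^nU^{1/2},\qquad\|c_{\le j}\|^2+\|a_{\le j}\|^2\lesssim h^{-2}2^jU^{2/3}\quad\text{for }j\le n .
\]
The Cauchy-Schwarz inequality gives
\[
\|c(x)a(x)\Psi\|^2\preceq h^{-2}U^{2/3}\sum_j2^j\bigl(\|a_j(x)\Psi\|^2+\|c_j(x)\Psi\|^2\bigr).
\]
The integral over $x$ of the sum is at most $\cW$. Therefore
\begin{equation}\label{B}
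\int_{|z|>2s}U(z)^{-2/3}\|\sB\Psi\|^2dz\preceq s^6h^{-2}\cW .
\end{equation}
So the terms with $\|\sB\Psi\|^2$ cost $\preceq h\cW s_2^{4/3}\lesssim h^{1/6-4\delta/3}(1+K)$.

Next we use \eqref{v} for $|z|\ge h^{1/4}$, and $v_X\le n_X$ for $|z|\le h^{1/4}$. This gives
\[
\int_{|z|>2s}U(z)^{2/3}v_X\,dz\lesssim h^{-2-1/6}s^2+h^{-3+5/24}s^3 .
\]
By \eqref{B} and the Cauchy-Schwarz inequality, the term $v_X^{1/2}\|\sB\Psi\|$ costs
\[
\preceq h^2\cW^{1/2}\bigl(h^{-13/12}+h^{-3/2+5/48}s_2^{1/2}\bigr)\lesssim h^{5/48-\delta/2}(1+K).
\]

Finally, let $\cK'$ be the integral of $XPX$ over the main range, so that $0\le\cK'\le\cK$. By \eqref{exch}, $h^3\Tr\cK'\gamma_p\lesssim h^2\cW$. With $\Pi_j=\pi_0+\dots+\pi_j$ we write
\[
\Gamma=\sum_j\bigl(\pi_j\Gamma\Pi_j+\Pi_{j-1}\Gamma\pi_j\bigr).
\]
Since $\Gamma\Gamma^*\le\gamma_p$ and $\Gamma^*\Gamma\le\gamma_h$, the $j$-th term has squared Hilbert-Schmidt norm at most $C2^{-j}\cW$. By \eqref{exch}, \eqref{op} and \eqref{tr},
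\[
\|\Pi_j\cK'P\Pi_j\|_2^2\le\|\Pi_j\cK'\Pi_j\|\,\Tr\cK'P\Pi_j\lesssim h^{-5}2^{3j/8}\min\{2^jh,1\}.
\]
Summing over $j$, we get
\[
h^3|\Tr\cK'\Gamma|\lesssim h^3\cW^{1/2}h^{-35/16}\lesssim h^{1/16}(1+K).
\]
All costs are now accounted for.
\end{proof}

\section{Proof of Bethe's formula}\label{s:proof}

The exceptional pairs in Theorem \ref{main} are the non-generic ones, which were counted in Theorem \ref{generic}. For generic pairs we put
\[
\epsilon_k=Z^{-4/3}E_k-\cE,\qquad u_k=h^{3/2}\ln k .
\]
The two lemmas below show that $\epsilon_k=\min\{3u_k^2/(2\pi^2g),\mu\}+o(1)$, uniformly in $k$. Subtracting the case $k=1$ gives \eqref{eq:main}. In both proofs we may pass to a subsequence along which $\lambda$ converges. The levels $e_j$ are now those of $H_*$, and we write $x_j=h^{-3/2}e_j$.

\begin{lemma}[Lower bound]\label{lower}
Uniformly in $k$, $\epsilon_k\ge\min\{3u_k^2/(2\pi^2g),\mu\}-o(1)$.
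\end{lemma}

\begin{proof}
Theorem \ref{corr} gives $\epsilon_1\ge-Ch^\delta$. Fix $0<E<\mu$ and suppose that $\epsilon_k\le E$. By Theorem \ref{corr}, on the span of the first $k$ eigenvectors of $\sH$ we have
\[
\dG(H_*)-\Tr H_*P\le E':=E+Ch^\delta .
\]
On the $N$-particle space, the essential spectrum of the operator on the left begins at or above $\mu-c_*>E'$. So this operator has at least $k$ eigenvalues not exceeding $E'$.

These eigenvalues belong to Slater determinants of eigenfunctions of $H_*$. Each is the sum of $|e_j|$ over the orbitals whose occupation differs from that in $P$. Therefore, for any fixed $\beta>0$,
\[
u_k\le\beta E'+h^{3/2}\sum_{|e_j|\le E'}d_j\ln\bigl(1+e^{-\beta|x_j|}\bigr).
\]
The sum runs over $O(h^{-3})$ orbitals, by the CLR bound. Hence those with $|x_j|\ge h^{-\delta}$ are negligible. For the others, Theorem \ref{levels} and \eqref{g} give
\[
u_k\le\beta E+g\int_\R\ln(1+e^{-\beta|x|})\,dx+o(1)=\beta E+\frac{\pi^2g}{6\beta}+o(1).
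\]
The best choice of $\beta$ yields $u_k\le\pi\sqrt{2gE/3}+o(1)$. Applying this to a fine finite grid of values of $E$ proves the lemma.
\end{proof}

\begin{lemma}[Upper bound]\label{upper}
Uniformly in $k$, $\epsilon_k\le\min\{3u_k^2/(2\pi^2g),\mu\}+o(1)$.
\end{lemma}

\begin{proof}
Fix $\beta>0$ and $B>0$, and put $f(x)=(1+e^{\beta x})^{-1}$. We call the levels with $|x_j|\le B$ \emph{active}. There are $O(L\ln L)$ of them, and they contain $O(h^{-3/2})$ orbitals. Let $m_j^*$ be the number of electrons that $\gamma_*$ puts in the level $j$.

The function $f(x)-\1_{x<0}$ is odd. Hence by Theorem \ref{levels}, uniformly in the interval $\cI$,
\begin{equation}\label{odd}
\sum_{j\text{ active},\ y_{l(j)}\in\cI}\bigl(d_jf(x_j)-m_j^*\bigr)=o(h^{-3/2}).
\end{equation}
We can therefore choose integers $0\le m_j\le d_j$ for the active levels such that
\[
\sum m_j=\sum m_j^*,\qquad\sum|m_j-d_jf(x_j)|=o(h^{-3/2}).
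\]
Fix an orthonormal basis in each level. Consider all Slater determinants that contain $m_j$ basis functions from each active level and agree with $P$ elsewhere. They are orthonormal and have $N$ electrons. By Stirling's formula and Theorem \ref{levels}, their number $n=\prod\binom{d_j}{m_j}$ satisfies
\begin{equation}\label{entropy}
h^{3/2}\ln n=-g\int_{-B}^B\bigl(f\ln f+(1-f)\ln(1-f)\bigr)\,dx+o(1).
\end{equation}

Such a determinant, with density matrix $\gamma$, has energy
\begin{equation}\label{slater}
\cE+\Tr H_*(\gamma-P)+h^3D(\rho_\gamma-\rho_{\gamma_*})-h^3\bigl(\cX(\gamma)-\cX(P)\bigr).
\end{equation}
By Theorem \ref{levels}, the second term is $g\int_{-B}^B|x|f(|x|)\,dx+o(1)$. By convexity, \eqref{exch} and \eqref{op},
\[
\cX(\gamma)-\cX(P)\ge\Tr\cK(\gamma-P)\ge-Ch^{-5/2}.
\]
So the last term in \eqref{slater} is at most $Ch^{1/2}$.

We average the third term over the $n$ determinants. Let $\bar\rho$ be the mean of $\rho_\gamma$, which is radial. The choices in different levels are independent, and each active orbital $u$ has $D(|u|^2)\lesssim\|\nabla u\|\lesssim h^{-1}$. Hence the mean of $D(\rho_\gamma-\bar\rho)$ is $O(h^{-5/2})$.

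To estimate $D(\bar\rho-\rho_{\gamma_*})$ we use \eqref{dual}. For $\psi$ as in that formula,
\[
\int\psi\,(\bar\rho-\rho_{\gamma_*})=\sum_{j\text{ active}}(m_j-m_j^*)\langle\psi\rangle_j ,
\]
where $\langle\psi\rangle_j$ is the expectation of $\psi$ in the level $j$. These expectations are bounded, by \eqref{op}. In the bulk channels they equal $\bar\psi(y_{l(j)})+O(h^{1/6})$, by the remark after Theorem \ref{levels}. The other channels contain $o(h^{-3/2})$ active orbitals. By \eqref{odd}, \eqref{BV} and summation by parts, the sum is $o(h^{-3/2})$, uniformly in $\psi$. Thus the mean of the third term in \eqref{slater} is $o(1)$.

The mean of the $n$ lowest eigenvalues is at most the mean energy of any $n$ orthonormal states. We conclude that
\[
\frac1n\sum_{k\le n}\epsilon_k\le g\int_\R|x|f(|x|)\,dx+o(1)=\frac{\pi^2g}{6\beta^2}+o(1).
\]
The $\epsilon_k$ are non-decreasing and at least $-o(1)$. Hence $\epsilon_k\le\pi^2g/(6\beta^2)+o(1)$ for all $k\le hn$. As $B\to\infty$, the main term in \eqref{entropy} tends to $u=\pi^2g/(3\beta)$, and $\pi^2g/(6\beta^2)=3u^2/(2\pi^2g)$. Using a fine finite grid of values of $\beta$, we get $\epsilon_k\le3u_k^2/(2\pi^2g)+o(1)$, uniformly for bounded $u_k$.

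Finally, $E_k$ is below the ground state energy of $N-1$ electrons. We repeat the construction with $\sum m_j=\sum m_j^*-1$. This adds $\mu-c_*$ to \eqref{slater}. Letting $\beta\to\infty$ gives $\epsilon_k\le\mu+o(1)$ for all $k$.
\end{proof}

\appendix
\section{Appendix: Results on the radial equation}\label{a:rad}

Here we prove Lemma \ref{rad}. Put $r=e^t$ and write the radial wave function as $u=r^{1/2}v$. The equation $H_lu=zu$ becomes
\[
h^2v_{tt}=\kappa^2v,\qquad\kappa^2=-\Phi-zr^2,
\]
where $\re\kappa>0$ for $\im z>0$. Let $v_\pm$ be the solutions that decay as $t\to\pm\infty$. We normalize $v_-$ at $-\infty$, independently of $z$. Put
\[
m_\pm=\mp h\,\frac{\p_tv_\pm}{v_\pm},\qquad a_\pm=\frac{\kappa-m_\pm}{\kappa+m_\pm}.
\]
For $\im z>0$ we have $\im m_\pm<0$. Hence $|a_\pm|\lesssim1$ whenever $\Phi+r^2\re z\ge0$ or $|\re z|\le\im z$.

For real $z=E$ with $\Phi+Er^2=p^2>0$, we define the Pr\"ufer angles by $m_\pm=p\cot\alpha_\pm$, with $\lfloor\alpha_\pm/\pi\rfloor$ the number of zeros that $v_\pm$ has passed. Then $\kappa=-ip$ and $a_\pm=-e^{2i\alpha_\pm}$. Away from eigenvalues, $N_l(E)=\lfloor(\alpha_-+\alpha_+)/\pi\rfloor$.

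Unless stated otherwise, these quantities are evaluated at $r=R$. We denote by $S_-(E)$ and $S_+(E)$ the integrals of $(\Phi+Er^2)_+^{1/2}\,dt$ over $r<R$ and $r>R$. A dot denotes $\p_z$.

\medskip\noindent\emph{Step 1. A rough bound.}
Let $|E|\lesssim h$. Where $p\ge h$ we have
\[
\p_t\alpha_-=\frac ph+\frac{p_t}{2p}\sin2\alpha_- ,
\]
and the total variation of $\ln p$ on this set is $O(\ln L)$. The set where $0\le p\le h$ consists of at most two intervals of bounded length, because $y\ge h^2/4$. Each forbidden interval contains at most one zero. So $v_-$ has $S_-(E)/(\pi h)+O(\ln L)$ zeros in $r<R$. Taking $R=\infty$ proves (a).

This number of zeros is the number of eigenvalues below $E$ with a Dirichlet condition at $R$, on the inner side. The Dirichlet condition changes the resolvent by an operator of rank one. Its trace norm is at most twice the inverse distance from $z$ to the two spectra. We integrate this around a rectangle of size $Ch^{-2}$ that crosses the real axis near $0$, at distance at least $h^{20}$ from both spectra. The result is $O(\ln L)$. Using one such crossing point on each side of $0$, we obtain
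\begin{equation}\label{rough}
|q_l(R)-S_-(0)/(\pi h)|\lesssim\ln L .
\end{equation}
This proves (c) if $\e\ge(\ln L)^{-10}$. We assume from now on that $\e$ is smaller.

If $\Phi(R)<0$, Agmon's estimate shows that each eigenfunction with $E\le h^{5/4}$ has mass at most $h^{-C}e^{-c/\e}$ on the forbidden side of $R$. This proves (c) in that case. So let $\Phi(R)>0$. Then $\Phi(R)\lesssim R\lesssim1$ and $\e\gtrsim h$.

\medskip\noindent\emph{Step 2. Real energies.}
Put $e_-=c\Phi(R)/R^2$ and $e_+=\min\{e_-,c\}$, with $c$ small. For $|E|\le e_\pm$,
\begin{equation}\label{WKB}
\alpha_\pm=\frac{S_\pm(E)}h+\frac\pi4+O\Bigl(\frac h\nu+\frac h{M-y}+\frac{h|\p_tp^2|}{p^3}\Bigr).
\end{equation}
This is the WKB approximation with Olver's error bounds \cite[Ch.~6, Thm.~2.2, and Ch.~11, Thm.~3.1]{Ol}. Away from the turning points, these bound the relative error by
\[
Ch\int\bigl(|\p_tp^2|^2|p|^{-5}+|\p_t^2p^2|\,|p|^{-3}\bigr)\,dt .
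\]
On a fixed interval containing one simple zero of a $C^3$ coefficient, they give the Airy approximation with an error of the order of the semiclassical parameter. We apply the latter after rescaling. For small $y$, we divide the equation by $y$ near the left turning point, and the parameter becomes $h/\nu$. For $y$ near $M$, we rescale $t-\ln r_c$ by $\sqrt{M-y}$, and the parameter becomes $h/(M-y)$. The integral above, over the remaining intervals, is bounded by the error in \eqref{WKB}.

The error in \eqref{WKB} is $O(\e)$. Let $T_\pm=\p_ES_\pm(0)$ and $\omega_\pm=h/T_\pm\gtrsim h$. Then $T_-+T_+=T(y)$ and $T_-/T(y)=\tau:=\tau_y(R)$. We need the bounds
\begin{equation}\label{class}
\omega_\pm\lesssim\e e_\pm,\qquad|\p_E^2S_\pm|\lesssim T_\pm/e_\pm\quad\text{for }|E|\le e_\pm .
\end{equation}
Since $|\Phi_t|\lesssim r$, the function $\Phi$ is comparable to $\Phi(R)$ on a $t$-interval of length $c\Phi(R)/R$ on either side of $R$. Hence $T_\pm\gtrsim R\,\Phi(R)^{1/2}$. Also $T_+\gtrsim1$ if $R$ is small. This gives the first bound.

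For the second, let $t_-$ be the point to the left of $R$ at which $\Phi=\Phi(R)/2$. Let $t_+$ be the corresponding point to the right, except that we take $t_+=\ln r_c$ if $R$ is below a small constant. Between $t_\pm$ and $\ln R$ we differentiate $\p_ES_\pm=\frac12\int r^2p^{-1}dt$ directly. Near the turning point we first integrate by parts, using $p^{-1}=2p_t/\p_tp^2$. This gives the second bound. We note also that the time of flight between $t_\pm$ and $\ln R$ is comparable to $T_\pm$.

Taking $R=r_c$ in \eqref{WKB} and \eqref{class} proves (b).

\medskip\noindent\emph{Step 3. Complex energies.}
Put $a_\pm^0(z)=-i\exp\bigl(2i(S_\pm(0)+zT_\pm)/h\bigr)$. We claim that
\begin{equation}\label{refl}
|a_\pm-a_\pm^0|+(\omega_\pm+|z|)\,|\dot a_\pm-\dot a_\pm^0|\preceq\e
\end{equation}
on the positive imaginary axis, and on the disc $|z|\le c\omega_\pm$.

Consider $(a_\pm-a_\pm^0)/(i+z/\omega_\pm)^2$ on the half strip $|\re z|\le e_\pm$, $\im z\ge0$. It is bounded and analytic. By \eqref{WKB} and \eqref{class}, it is $O(\e)$ on the bottom and on the sides. By the Phragm\'en-Lindel\"of principle,
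\[
|a_\pm-a_\pm^0|\preceq\e\qquad\text{for }\im z\ge0,\quad|z|\le2\omega_\pm\ln^2L .
\]

For $\omega=\im z\ge\omega_\pm\ln^2L$ and $|\re z|\le\omega$, we use the Riccati equation
\[
\mp\p_ta_\pm=-\frac{2\kappa}h\,a_\pm\mp\frac{\kappa_t}{2\kappa}(1-a_\pm^2)
\]
between $t_\pm$ and $\ln R$. On this interval,
\[
|a_\pm|\lesssim1,\qquad|\kappa|^2\gtrsim\Phi+\omega r^2,\qquad\re\kappa\gtrsim\frac{\omega r^2}{(\Phi+\omega r^2)^{1/2}} .
\]
Hence $h^{-1}\int\re\kappa\,dt\gtrsim\min\{\omega/\omega_\pm,1/\e\}\gtrsim\ln^2L$. In Duhamel's formula the initial value is thus damped by $e^{-c\ln^2L}$. We integrate the two source terms by parts once, using the equation again for the term with $a_\pm^2$. They are bounded by
\[
Ch\sup\frac{|\kappa_t|}{|\kappa|^2}+Ch\int\Bigl(\frac{|\kappa_{tt}|}{|\kappa|^2}+\frac{|\kappa_t|^2}{|\kappa|^3}\Bigr)dt\preceq\e .
\]
So $|a_\pm|\preceq\e$ in this region, where $a_\pm^0$ is negligible. For $\omega\ge h^{-C}$, the same estimate gives $|a_\pm|\lesssim\omega^{-1/4}$.

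Since $|a_\pm|=1$ on the real axis, $\ln(a_\pm/a_\pm^0)$ extends by reflection to the disc $|z|\le\omega_\pm$, where it is $\preceq\e$. Cauchy's estimates now give \eqref{refl}.

The zeros of $1-a_-a_+$ near the origin are the eigenvalues of $H_l$. From \eqref{refl} we obtain, for $z=i\omega$ with $\omega>0$,
\begin{equation}\label{denom}
|a_-a_+|<1,\qquad|1-a_-a_+|\gtrsim\min\{1,(\omega+h^{10})/h\}.
\end{equation}

\medskip\noindent\emph{Step 4. The charge inside radius $R$.}
By Krein's formula for the Dirichlet condition at $R$,
\begin{equation}\label{krein}
\begin{split}
\Tr(H_l-z)^{-1}\1_{r<R}&=-\frac{\dot v_-}{v_-}-\frac{\dot m_-}{m_-+m_+}\\
&=-\p_z\ln\bigl[\kappa^{-1/2}(\kappa+m_-)v_-\bigr]+\frac{\dot a_-a_+}{1-a_-a_+}-\frac{\dot\kappa}{2\kappa}\,\frac{a_+-a_-}{1-a_-a_+}.
\end{split}
\end{equation}
The number $\pi q_l(R)$ is the imaginary part of the integral of \eqref{krein} along a path in the upper half plane from a point below the spectrum to $0$. We take a large quarter circle, followed by the imaginary axis.

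The first term contributes exactly $\alpha_-(0)-\pi/4=S_-(0)/h+O(\e)$. The other two contribute nothing on the quarter circle in the limit of infinite radius, since $a_\pm=O(|z|^{-1/2})$ there. The range $\omega\ge h^{-C}$ is negligible as well.

In the third term, $|\dot\kappa/\kappa|\lesssim(e_-+\omega)^{-1}$ and $|a_\pm^0|=e^{-2\omega/\omega_\pm}$. By \eqref{class}, \eqref{refl} and \eqref{denom}, its integral is $\preceq\e$.

In the second term we write
\[
\dot a_-a_+=\tau\,\p_z(a_-a_+)+\bigl[(1-\tau)\dot a_-a_+-\tau a_-\dot a_+\bigr].
\]
The bracket vanishes if $a_\pm$ is replaced by $a_\pm^0$. By \eqref{refl} it is $\preceq\e/(h+\omega)$, so by \eqref{denom} it contributes $\preceq\e$. The remaining part contributes
\[
-\tau\arg\bigl(1-e^{2i(\alpha_-+\alpha_+)}\bigr)=\tau\bigl(\pi N_l+\tfrac\pi2-\alpha_--\alpha_+\bigr)=\pi\tau(N_l-\theta_l)+O(\e),
\]
where the angles are taken at $E=0$. This proves (c).

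For (d), let $\tilde\tau(R)$ be the mass of $u$ inside radius $R$. Taking the residue in \eqref{krein} and using \eqref{refl}, we get $|\tilde\tau(R)-\tau_y(R)|\preceq h^{1/4}$ if $\Phi(R)\ge h^{1/2}$. If $\Phi(R)\le-h^{1/2}$, the difference is negligible by Agmon's estimate. Across the two intervals where $|\Phi|\le h^{1/2}$, the function $\tau_y$ changes by $O(h^{1/4}(M-y)^{-1/2})$, by \eqref{I}. Since $\tilde\tau$ is monotone, $|\tilde\tau-\tau_y|\lesssim h^{1/5}$ for all $R$.

For $R\le cy$ we have $\tau_y=0$, while $\tilde\tau$ is negligible and, by \eqref{op}, also $O(R)$. Hence
\[
\int_0^\infty(\tilde\tau-\tau_y)^2R^{-2}\,dR\lesssim h^{2/5}/y\le h^{1/3},
\]
and (d) follows from \eqref{dual}.\qed

\section{Appendix: Bounds on spectral projections}\label{a:proj}

Here we prove Lemma \ref{proj} with multipliers of Morawetz type; compare \cite{PV}. For a real vector field ${\bf X}$ and a real function $\zeta$, integration by parts gives
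\begin{align}
\re\langle H_0f,(2{\bf X}\cdot\nabla+\operatorname{div}{\bf X})f\rangle&=2h^2\!\int\nabla\bar f\cdot(D{\bf X})\nabla f+\int\bigl({\bf X}\cdot\nabla V-\tfrac{h^2}2\Delta\operatorname{div}{\bf X}\bigr)|f|^2,\label{mult}\\
h^2\!\int\zeta|\nabla f|^2&=\re\langle H_0f,\zeta f\rangle+\int\bigl(\zeta V+\tfrac{h^2}2\Delta\zeta\bigr)|f|^2 .\label{energy}
\end{align}
Let $\|f\|=1$, and let $e\ge h$ satisfy $\|H_0f\|\lesssim e$. Let $\chi$ be a smooth cutoff that equals $1$ on $[0,1]$ and vanishes beyond $2$.

\medskip\noindent\emph{A weighted bound.} We claim that
\begin{equation}\label{43}
w:=\langle f,r^{-4/3}f\rangle\lesssim e/h .
\end{equation}
For $e\ge h^{-2}$, Hardy's inequality gives $w\lesssim\|\nabla f\|^{4/3}\lesssim(e/h^2)^{2/3}\le e/h$. For $e\le h^{-2}$, put $\varrho=c/(1+e)$ with $c$ small, and take
\[
{\bf X}=x\,r^{-1/3}\chi(r/\varrho),\qquad\zeta=\tfrac23r^{-1/3}\chi(r/\varrho)^2 .
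\]
For $r\le\varrho$ we have
\[
D{\bf X}\ge\zeta,\qquad2\zeta V+{\bf X}\cdot\nabla V\ge\tfrac14r^{-4/3},\qquad\Delta\zeta-\tfrac12\Delta\operatorname{div}{\bf X}\ge0 .
\]
We insert \eqref{energy} into \eqref{mult}. By \eqref{energy} with another cutoff, the region $\varrho\le r\le2\varrho$ contributes $O(\varrho^{-4/3})$, and
\[
h\|r^{2/3}\nabla f\|_{L^2(r\le2\varrho)}\lesssim1+hw^{1/4}.
\]
Thus $w\lesssim\varrho^{-4/3}+e/h+ew^{1/4}$, which implies \eqref{43}.

Since $|\varphi|\lesssim h^{3/2-\delta}(1+r^{-1/2})$, the bound \eqref{rel} follows. In particular, a normalized $f$ in the range of $\Pi_e$ has $\|H_0f\|\lesssim e$. By H\"older's inequality it satisfies $\langle f,r^{-a}f\rangle\lesssim(e/h)^{3a/4}$ for $0\le a\le4/3$. The case $a=1/2$ is the first bound in \eqref{op}. The case $a=1$, summed over dyadic spectral intervals, gives the second.

\medskip\noindent\emph{Pointwise bounds.} Let $|x_0|\ge h^2$, $U=U(x_0)$, $e\lesssim U$ and $\varrho=\min\{1,|x_0|\}/8$. In \eqref{mult} we take
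\[
{\bf X}=\chi(|x-x_0|/\varrho)\,\frac{x-x_0}{|x-x_0|}.
\]
Then $D{\bf X}\ge-CU$ and $-\frac12\Delta\operatorname{div}{\bf X}=4\pi\delta_{x_0}+O(U^3)$. On the ball of radius $4\varrho$ about $x_0$ we have $|V|\lesssim U$ and $|\nabla V|\lesssim U^2$. Let $m$ be the mass of $f$ in this ball. Using \eqref{energy} for the gradient terms and Hardy's inequality for $\|f\operatorname{div}{\bf X}\|$, we obtain
\[
h^2|f(x_0)|^2\lesssim U^2m+(e/h)U^{1/2}.
\]
We have $m\le1$ and, by \eqref{43}, $m\lesssim U^{-4/3}e/h$. Hence
\begin{equation}\label{point}
|f(x_0)|^2\lesssim h^{-3}\min\{eU^{2/3},U^{3/2}\}.
\end{equation}
For $|x_0|\le h^2$, the embedding of $H^2$ in $L^\infty$ on the scale $h^2$ gives $|f(x_0)|^2\lesssim h^{-6}\int_{r\le3h^2}|f|^2+h^{-2}e^2$. This again implies \eqref{point}. Taking the supremum over $f$ in the range of $\Pi_e$ proves the second bound in \eqref{pt}. It also proves the first for the eigenvalues above $-CU(x_0)$.

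Eigenvalues below $-CU(x_0)$ exist only if $|x_0|\ge h^2$, and by the CLR bound there are $O(h^{-3}U^{-3/2})$ of them. For each of the corresponding eigenfunctions, $|u|^2$ is subharmonic in the ball of radius $\varrho$ about $x_0$. So $|u(x_0)|^2\lesssim U^3$. This completes the proof of \eqref{pt}.

Finally, $V-\varphi\le-\mu/2$ outside a fixed ball $r\le R_2$. By the eigenvalue equation, an eigenfunction $u$ of $H$ with non-positive eigenvalue therefore satisfies
\[
\langle u,(1+r^{-1}-h^2\Delta)u\rangle\lesssim\int_{r\le R_2}r^{-1}|u|^2 .
\]
Summing over $u$ and using \eqref{pt} gives \eqref{tr}.\qed

\begin{thebibliography}{99}
\bibitem{Ba} V. Bach, Error bound for the Hartree-Fock energy of atoms and molecules, Commun. Math. Phys. 147 (1992).
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Correlation energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021).
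\bibitem{Be} H. A. Bethe, An attempt to calculate the number of energy levels of a heavy nucleus, Phys. Rev. 50 (1936).
\bibitem{CFS} A. C\'ordoba, C. Fefferman and L. Seco, Weyl sums and atomic energy oscillations, Rev. Mat. Iberoamericana 11 (1995).
\bibitem{DF} V. A. Dzuba and V. V. Flambaum, Exponential increase of energy level density in atoms: Th and Th II, arXiv:1003.4576.
\bibitem{ES} B.-G. Englert and J. Schwinger, Atomic-binding-energy oscillations, Phys. Rev. A 32 (1985).
\bibitem{FL} C. Fefferman and R. de la Llave, Relativistic stability of matter I, Rev. Mat. Iberoamericana 2 (1986).
\bibitem{FS} C. Fefferman and L. Seco, On the Dirac and Schwinger corrections to the ground-state energy of an atom, Adv. Math. 107 (1994).
\bibitem{FS2} C. Fefferman and L. Seco, Aperiodicity of the Hamiltonian flow in the Thomas-Fermi potential, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{GS} G. M. Graf and J. P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994).
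\bibitem{HPR} C. Hainzl, M. Porta and F. Rexze, On the correlation energy of interacting fermionic systems in the mean-field regime, Commun. Math. Phys. 374 (2020).
\bibitem{Hu} W. Hughes, An atomic energy lower bound that agrees with Scott's correction, Adv. Math. 79 (1990).
\bibitem{IS} V. Ivrii and I. M. Sigal, Asymptotics of the ground state energies of large Coulomb systems, Ann. of Math. 138 (1993).
\bibitem{Ke} D. G. Kendall, On the number of lattice points inside a random oval, Quart. J. Math. 19 (1948).
\bibitem{Le} P. Leboeuf, Level density of a Fermion gas: average growth, fluctuations, universality, arXiv:nucl-th/0504026.
\bibitem{Li} E. H. Lieb, Thomas-Fermi and related theories of atoms and molecules, Rev. Mod. Phys. 53 (1981).
\bibitem{LS} E. H. Lieb and B. Simon, The Thomas-Fermi theory of atoms, molecules and solids, Adv. Math. 23 (1977).
\bibitem{Ol} F. W. J. Olver, Asymptotics and Special Functions, Academic Press, 1974.
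\bibitem{OAI} OpenAI, Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms, and Generalized ionization energies for full Coulomb atoms, preprints, github.com/openai/math (2026).
\bibitem{PV} B. Perthame and L. Vega, Morrey-Campanato estimates for Helmholtz equations, J. Funct. Anal. 164 (1999).
\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.
\bibitem{SW} H. Siedentop and R. Weikard, On the leading energy correction for the statistical model of the atom: interacting case, Commun. Math. Phys. 112 (1987), and On the leading correction of the Thomas-Fermi model: lower bound, Invent. Math. 97 (1989).
\bibitem{Si} B. Simon, Schr\"odinger operators in the twenty-first century, in Mathematical Physics 2000, Imperial College Press, 2000.
\bibitem{So} J. P. Solovej, Proof of the ionization conjecture in a reduced Hartree-Fock model, Invent. Math. 104 (1991).
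\bibitem{SS} J. P. Solovej and W. L. Spitzer, A new coherent states approach to semiclassics which gives Scott's correction, Commun. Math. Phys. 241 (2003).
\end{thebibliography}
\end{document}
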